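\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\pk}{{\mathbb{P}^k}}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title{Dynamical Green currents are smoothly laminar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be the Green current of a holomorphic endomorphism of $\mathbb{CP}^k$, and let $J_q$ be the support of $T^q$. By an example of Dujardin, $T^q$ need not be an integral of holomorphic disks outside $J_{q+1}$. We prove that it is always an integral of disjoint pieces of $C^\infty$ manifolds, holomorphic to infinite order, along which the iterates grow at most polynomially. Along the way we prove Dujardin's conjecture on Fatou directions in every codimension. Under a gap condition on local volume growth we obtain holomorphic disks. The main tool is a geometric intersection estimate in arbitrary dimension. It also shows that almost every rational map, for the bifurcation measure, is Collet--Eckmann.
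\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Consider a holomorphic endomorphism $f$ of $\pk$ of degree $d\geq 2$, with Green current $T$. The sets $J_q=\supp(T^q)$ decrease from the Julia set $J_1$ to the support $J_k$ of the equilibrium measure, which is expanding by the work of Briend and Duval \cite{bd}. For $q<k$ it has been expected since Forn\ae ss and Sibony \cite{fs2} that $J_q\setminus J_{q+1}$ is swept out by leaves of codimension $q$ along which $f$ does not expand, and that $T^q$ is an integral over these leaves.

When the leaves can be taken to be compatible holomorphic disks, $T^q$ is called \emph{laminar} \cite{bls}. On $\pp^2$, laminarity is known for Axiom A maps \cite{fs-hyp}, for post-critically finite maps \cite{dt-genre}, and in the basins of certain attracting sets \cite{daurat}. It also holds for $T^{k-1}$ in the basin of infinity of a regular polynomial map of $\cc^k$ \cite{bj}. However, Dujardin \cite{nonlam} found skew products over a Siegel disk for which it fails: a subset of $J_1\setminus J_2$ of positive trace measure meets no \emph{Fatou disk}, that is, no holomorphic disk on which the iterates are normal. This left the integral structure of $T^q$ for a general $f$ undescribed, even for $k=2$.

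\medskip

In higher dimension the infinitesimal picture was incomplete too. The main conjecture of \cite{fatou} asserts that at almost every point of $J_q\setminus J_{q+1}$, the tangent vectors $v$ with $\limsup\frac1n\log\norm{df^n v}\leq 0$ form a subspace of codimension exactly $q$, and that this limsup is at least $\frac12\log d$ for all other vectors. It is proved there that the codimension is at most $q$, and that the conjecture holds for $q=1$. Replacing the second limsup by a liminf is proposed as a further goal.

The obstacle for $q\geq 2$ is geometric. By results of Dinh \cite{dinh-lamin} and De Th\'elin \cite{dt-critere}, a variety with a suitable curvature bound has bounded geometry on most of its volume. One needs to know that the same part carries most of its intersection with a given current. This is known for curves, and its extension to higher dimension is the main open problem in \cite[\S 1.3]{icm}.

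\medskip

We prove an estimate of this kind in every dimension. We deduce that the expected description of $J_q\setminus J_{q+1}$ holds for all $f$, $k$ and $q$, provided that the leaves are taken in the $C^\infty$ category.

\subsection{Setting and main results}
Fix $1\leq q\leq k-1$ and put $p=k-q$. Let $\omega$ be the Fubini--Study form and $\sigma=T^q\wedge\omega^p$ the trace measure of $T^q$. We recall that $f^*T=d\cdot T$ and $T=\omega+dd^cg$, with $g$ H\"older continuous \cite{ds}.

A \emph{smooth plaque} is a set which, in affine coordinates on $\cc^p\times\cc^q$, has the form $M=\set{(z,h(z)),\ z\in E}$. Here $E\subset\cc^p$ is a compact set of positive Lebesgue measure, $h:\cc^p\to\cc^q$ is $C^\infty$, and $\bar\partial h$ vanishes to infinite order on $E$. Integration over $M$ defines a positive current $[M]$ of bidimension $(p,p)$.

\begin{thm}\label{thm:smooth}
Let $f$ be any holomorphic endomorphism of $\pk$ of degree $d\geq2$. There exist a constant $A$ and a measured family $(M_\alpha)$ of pairwise disjoint smooth plaques such that
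$$T^q=\int [M_\alpha]\,d\alpha\quad\text{in }\pk\setminus J_{q+1},$$
and such that for every $\alpha$, the Lipschitz constant of $f^n|_{M_\alpha}$ is $O(n^A)$.
\end{thm}

By \cite{nonlam}, the plaques cannot be replaced by holomorphic disks in this statement. Their tangent spaces are given by the next theorem, which proves the conjecture of \cite{fatou} in its liminf form.

\begin{thm}\label{thm:directions}
There exists $A$ such that for $\sigma$-a.e.\ $x\notin J_{q+1}$, the tangent vector of $T^q$ at $x$ is decomposable, and the $p$-plane $\F_x$ that it spans satisfies, for all large $n$,
$$\norm{df^n_x v}\leq n\norm v\ \text{ if } v\in\F_x,\qquad
\norm{df^n_x v}\geq n^{-A}d^{n/2}\norm v\ \text{ if } v\perp\F_x .$$
\end{thm}

On compact sets disjoint from $J_{q+1}$, the growth of $(q+1)$-dimensional volumes is always $O(d^{qn})$. Laminarity can only fail when this bound is nearly attained. Call a sequence \emph{negligible} if it is $O(n^{-B})$ for every $B$.

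\begin{thm}\label{thm:laminar}
Let $U\subset\pk$ be open, and assume that for every compact $K\subset U$ the sequence
\begin{equation}\label{eq:gap}
d^{-qn}\int_K (f^n)^*\omega^{q+1}\wedge\omega^{p-1}
\end{equation}
is negligible. Then $T^q$ is laminar in $U$, and its disks $\Delta$ satisfy $\diam f^n(\Delta)\to0$.
\end{thm}

No invariant measure or trapping region is needed. For $q=k-1$, the integral in \eqref{eq:gap} is the mean number of $n$-th preimages of a point that lie in $K$. The hypothesis then holds in the basin of infinity of a regular polynomial map, and in the basin of any attracting set of small topological degree \cite{daurat,daurat-taflin}. In the examples of \cite{nonlam} this number is comparable to $d^n$, so the threshold $d^{qn}$ is the right one.

\medskip

We now state the geometric estimate behind these results. Let $D\subset\cc^N$ be a bounded convex domain, $X$ a complex manifold of dimension $\ell$, and $\iota:X\to D$ a proper holomorphic map with finite fibers, for instance the inclusion of a closed submanifold. As in \cite{icm}, $\iota$ has \emph{size $r$} at $x$ if it maps a neighborhood of $x$ biholomorphically onto a graph of slope at most $1$ over the ball of radius $r$ in its tangent space. Let $X^r$ be the set of such points. Put
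$$\beta=dd^c\abs{\iota}^2,\qquad \kappa=dd^c\log\norm{\wedge^\ell d\iota},\qquad V(X)=\int_X\beta^\ell+\int_X\kappa\wedge\beta^{\ell-1}.$$
The positive closed current $\kappa$ does not depend on the local coordinates used on $X$. For a submanifold, it is the pull-back of the K\"ahler form of the Grassmannian under the Gauss map.

\begin{thm}\label{thm:size}
Let $K\subset D$ be compact and let $\varphi$ be a continuous psh function on $D$. There is a function $\e(r)$, tending to $0$ with $r$, such that for all $X$ and $\iota$ as above,
$$\int_{\iota^{-1}(K)\setminus X^r}(dd^c\varphi\circ\iota)^\ell\leq\e(r)\,V(X).$$
If $\varphi$ is H\"older continuous, then $\e(r)=O(r^c)$, where $c>0$ depends only on $N$ and on the H\"older exponent.
\end{thm}

For $\ell=1$ this is a form of Dujardin's geometric intersection theorem (see \cite[\S1.3]{icm}). The new ingredient is to describe the region of bad geometry by a plurisubharmonic function, which is provided by Oka's theorem on Riemann domains.

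\medskip

Theorem \ref{thm:size} has a consequence in parameter space. Let $\mu_{\rm bif}$ be the bifurcation measure on the moduli space of rational maps of degree $d$. The dynamics of a typical map for this measure is listed as an open problem in \cite[\S2.1]{icm}.

\begin{thm}\label{thm:ce}
For $\mu_{\rm bif}$-a.e.\ rational map $f$ and every critical point $c$ of $f$,
$$\liminf_{n\to\infty}\frac1n\log\abs{(f^n)'(f(c))}\geq\frac{\log d}2 .$$
\end{thm}

For quadratic polynomials the Collet--Eckmann property is typical by Graczyk--\'Swi\k{a}tek \cite{gs} and Smirnov \cite{smirnov}. For the bifurcation current of a single critical point, the corresponding bound is due to De Th\'elin, Gauthier and Vigny \cite{dgv}. Collet--Eckmann maps in $\supp(\mu_{\rm bif})$ were studied in \cite{agmv}.

\medskip

Theorems \ref{thm:smooth} to \ref{thm:size} are proved in \S\ref{sec:proofs}. Section \ref{sec:further} contains the proof of Theorem \ref{thm:ce} and a discussion of what remains open.

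\section{Proof of the main results}\label{sec:proofs}

The letters $C$ and $c$ denote positive constants which may change from line to line. We often use the inverse function theorem in the following form. Let $b,s\leq1$. If a holomorphic map $B(0,s)\subset\cc^\ell\to\cc^\ell$ is bounded by $C$, and its differential at $0$ has an inverse of norm at most $1/b$, then it has a $2/b$-Lipschitz inverse branch on a ball of radius $cb^2s^2$.

\subsection{Intersections and bounded geometry}
Here we prove Theorem \ref{thm:size}. Functions on $D$ are identified with their pull-backs to $X$, and $\int_K$ means $\int_{\iota^{-1}(K)}$. Constants do not depend on $X$, unless otherwise stated.

We need the Chern--Levine--Nirenberg (CLN) inequality with a weight. Let $v\geq0$ be locally integrable on $X$, with $dd^cv\geq-\Theta$, where $\Theta$ is positive and closed. Let $\Xi$ be a smooth positive closed $(\ell-1,\ell-1)$-form, and let $\phi$ be smooth and psh on $D$, with $\abs\phi\leq1$. If $K'\subset D$ is a compact neighborhood of $K$, then
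\begin{equation}\label{eq:cln}
\int_K v\,dd^c\phi\wedge\Xi\leq C\int_{K'}(v\beta+\Theta)\wedge\Xi .
\end{equation}
Indeed we may assume that $K$ is a small ball. A regularized maximum with a quadratic function gives $\tilde\phi$ with $0\leq\tilde\phi\leq C\chi$, where $\chi$ is a fixed cutoff in $K'$, such that $dd^c\tilde\phi+C\beta$ is positive and dominates $dd^c\phi$ on $K$. Then
$\int v\,dd^c\tilde\phi\wedge\Xi\leq C\int\chi(dd^cv+\Theta)\wedge\Xi$,
and one integrates by parts.

The next lemma passes from volume to Monge--Amp\`ere measures. Its regularization scheme is a familiar one for H\"older potentials, see \cite{dns}. Fix a smooth convex function $\psi$ on $\rr$ with $\psi=0$ on $(-\infty,0]$, $\psi''>0$ on $[1,2]$, and $\psi'=1$ on $[3,\infty)$.

\begin{lem}\label{lem:interpolation}
Let $L$ be a coordinate projection of $\cc^N$ (possibly the identity) and $\varphi$ a continuous psh function on $L(D)$. Put $\beta'=dd^c\abs{L\iota}^2$ and $S=dd^c(\varphi\circ L\iota)$. Let $u:X\to[0,\infty]$ be continuous, and locally Lipschitz where it is finite. Let $\Theta$ be a positive closed $(1,1)$-current. Assume that for some $a,V>0$ and all $t\geq0$,
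\begin{enumerate}[\rm(a)]
\item $dd^c\psi(u-t)+\Theta\geq\psi''(u-t)\,du\wedge d^cu$;
\item $\int_X(1+u)\beta^\ell+\int_X\Theta\wedge\beta^{\ell-1}\leq V$;
\item $\int_{\set{u>t}}(\beta')^\ell\leq Ve^{-at}$.
\end{enumerate}
Then $\int_{K\cap\set{u>t}}S^\ell\leq V\e_0(t)$, where $\e_0(t)\to0$ as $t\to\infty$, and $\e_0$ does not depend on $X$, $u$, $\Theta$ or $V$. If $\varphi$ is H\"older, then $\e_0(t)=O(e^{-ct})$, with $c$ depending only on $a$, $\ell$ and the H\"older exponent.
\end{lem}

\begin{proof}
Shrink $D$ slightly, and let $\varpi$ be a modulus of continuity of $\varphi$. Since $\set{u>t}$ is open and $K$ may be enlarged, uniform approximation reduces us to smooth $\varphi$, as long as the bounds involve only $\varpi$ and $\sup\abs\varphi$.

Fix $1\leq j\leq\ell$ and put $\Xi=S^{j-1}\wedge(\beta')^{\ell-j}$. Note that $0\leq\psi(u-t)\leq u$. By (b), the usual CLN inequality, and repeated use of \eqref{eq:cln}, the measures $\beta\wedge\Xi$, $\Theta\wedge\Xi$ and $\psi(u-t)\beta\wedge\Xi$ have mass $O(V)$ over compact subsets of $D$. Testing (a) against a cutoff times $\Xi$ shows that the same holds for $du\wedge d^cu\wedge\Xi$ restricted to $\set{t+1\leq u\leq t+2}$.

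Choose compact sets $K=K_\ell\Subset\dots\Subset K_0\subset D$, and a cutoff $\chi$ supported in $K_{j-1}$ and equal to $1$ on $K_j$. Put $v=\chi\,\theta(u-t)$, where $\theta$ is smooth and increases from $0$ to $1$ on $[1,2]$, being constant on either side. We have just shown that $\int dv\wedge d^cv\wedge\Xi\leq CV$.

Let $\varphi_s$ be the convolution of $\varphi$ at scale $s$, and $\rho=(\varphi-\varphi_s)\circ L\iota$. We have $\abs\rho\leq\varpi(s)$, and $\pm dd^c\rho\leq dd^c(\varphi+\varphi_s)$. From $2d\rho\wedge d^c\rho=dd^c(\rho^2)-2\rho\,dd^c\rho$ and the CLN inequality we get $\int_{K_{j-1}}d\rho\wedge d^c\rho\wedge\Xi\leq CV\varpi(s)$. Now write
$$\int vS\wedge\Xi=\int v\,dd^c\varphi_s\wedge\Xi-\int dv\wedge d^c\rho\wedge\Xi,$$
and use $dd^c\varphi_s\leq Cs^{-2}\beta'$ together with the Cauchy--Schwarz inequality. Setting
$$a_j(t)=\frac1V\int_{K_j\cap\set{u>t}}S^j\wedge(\beta')^{\ell-j},$$
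we obtain $a_j(t+2)\leq Cs^{-2}a_{j-1}(t)+C\varpi(s)^{1/2}$ for all small $s$. Since $a_0(t)\leq e^{-at}$, both assertions follow by induction on $j$, taking for $s$ the fourth root of the previous bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:size}]
Write $V=V(X)$, which we may assume finite. Let $\Pi$ be the orthogonal projection onto an $\ell$-plane, $\Jac$ the Jacobian of $\Pi\iota$ in local coordinates, and
$$\vartheta=\abs{\Jac}/\norm{\wedge^\ell d\iota}\leq1 .$$
At a point where $\iota$ is an immersion, $\vartheta$ is, as a function of $\Pi$, the norm of a Pl\"ucker coordinate. Hence $\vartheta^{-a}$ is integrable on the Grassmannian for some $a>0$, and by unitary invariance its integral does not depend on the point. We may therefore fix $\Pi$ such that
\begin{equation}\label{eq:theta}
\int_X\vartheta^{-a}\beta^\ell\leq CV.
\end{equation}
Put $R=\set{\Jac=0}$ and $\Theta=2dd^c\log\abs\Jac=2\kappa+2dd^c\log\vartheta$. By \eqref{eq:theta} and Stokes' formula, $\Theta\wedge\beta^{\ell-1}$ has mass $O(V)$ over compact sets.

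The manifold $X$ is Stein, being finite over $D$, so $X\setminus R$ is Stein. The map $\Pi\iota$ makes it an unramified Riemann domain over $\cc^\ell$. Let $\delta(x)$ be the radius of the largest ball about $\Pi\iota(x)$ on which the inverse branch through $x$ is defined. By Oka's theorem \cite[Thm.~5.4.6]{hormander}, $-\log\delta$ is psh on any Stein Riemann domain. We also need three elementary facts.
\begin{itemize}
\item[-] In the coordinates $\Pi\iota$, the function $\delta$ is locally $1$-Lipschitz, and $\abs{\nabla\delta}=1$ almost everywhere. Indeed the maximal ball has a boundary point across which the branch does not extend, and $\delta$ decreases at unit speed towards that point.
\item[-] $\delta$ tends to $0$ along $R$. Otherwise Montel's theorem and the properness of $\iota$ would give an inverse branch through a point of $R$.
\item[-] Locally on $X$, the inverse function theorem gives $\delta\geq c\abs\Jac^2$. This constant depends on $X$, but it is used only qualitatively.
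\end{itemize}
Put $u=\log^+(1/\delta)$, with $u=\infty$ on $R$. The function $\psi(u-t)+2\log\abs\Jac$ is psh off $R$ and locally bounded above, so it extends across $R$ as a psh function. The chain rule on $X\setminus R$ now gives property (a) of Lemma \ref{lem:interpolation}.

Let $\beta_\Pi=dd^c\abs{\Pi\iota}^2$, so that $\beta_\Pi\leq\beta$ and $\beta_\Pi^\ell=\vartheta^2\beta^\ell$. Almost everywhere on $\set{u>0}$,
$$du\wedge d^cu\wedge\beta_\Pi^{\ell-1}=c\,e^{2u}\vartheta^2\beta^\ell .$$
Let $\chi$ be a cutoff on $D$, equal to $1$ on a convex neighborhood $D'$ of $K$. The integral $H=\int\chi u\beta^\ell$ is finite by the third fact. Test (a) against $\chi^3\beta_\Pi^{\ell-1}$, using $dd^c(\chi^3)\leq C\chi\beta$. This gives
$$e^{2t}\int_{\set{t+1\leq u\leq t+2}}\chi^3\vartheta^2\beta^\ell\leq C(V+H).$$
Multiply by $e^{-t}$ and sum over integers $t\geq0$ to get $\int\chi^3e^u\vartheta^2\beta^\ell\leq C(V+H)$. For $b=a/(a+2)$ we have $e^{bu}=(e^u\vartheta^2)^b(\vartheta^{-a})^{1-b}\leq e^u\vartheta^2+\vartheta^{-a}$. Hence, by \eqref{eq:theta},
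$$\int\chi^3e^{bu}\beta^\ell\leq C(V+H).$$
Since $(\chi u)^3\leq C\chi^3e^{bu}$, H\"older's inequality yields $H^3\leq CV^2(V+H)$, and so $H\leq CV$.

Thus (b) and (c) hold over $D'$, with $L$ the identity and $CV$ in place of $V$. Lemma \ref{lem:interpolation} then bounds the mass of $\set{\delta<e^{-t}}$. Finally, suppose $\delta(x)\geq s$ with $s\leq1$. The inverse branch followed by $\iota$ is a bounded map on a ball of radius $s$, and its differential does not decrease norms. The inverse function theorem and the Cauchy estimates show that $\iota$ has size $cs^2$ at $x$. The theorem follows.
\end{proof}

\subsection{Proofs of the dynamical statements}
We return to $f$. From now on, ``almost every $x$'' refers to the restriction of $\sigma$ to $\pk\setminus J_{q+1}$, and ``large $n$'' means $n\geq n_0(x)$. Exponents of $n$ never depend on $x$. We put $\Omega_n=\omega+(f^n)^*\omega$.

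\medskip

{\noindent\em Step 1: mass estimates.}
Bounds of the following kind go back to \cite{dt-selle,dinh-attr}.

\begin{lem}\label{lem:mass}
Let $K$ be a compact set disjoint from $J_{q+1}$. Consider a product of $k$ factors, $j$ of which have the form $(f^m)^*\omega$ or $d^mT$, with various $m\leq n$, while the others equal $\omega$. Its mass on $K$ is $O(d^{n\min(j,q)})$.
\end{lem}

\begin{proof}
If $\Xi$ is positive and closed and $\chi$ is a cutoff supported outside $J_{q+1}$, then
$$\int\chi\,(f^m)^*\omega\wedge\Xi=\int\chi\,d^mT\wedge\Xi-\int(g\circ f^m)\,dd^c\chi\wedge\Xi .$$
So, at the cost of enlarging $K$, each factor $(f^m)^*\omega$ may be replaced by $d^mT+C\omega$. It remains to expand the product and to use $T^{q+1}=0$.
\end{proof}

We recall an argument from \cite{fatou}. Write $T^q=t_x\,\sigma$, where $t_x$ is a positive combination of decomposable $(p,p)$-vectors, and let $\F_x$ be the span of the corresponding $p$-planes. By Lemma \ref{lem:mass},
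\begin{equation}\label{eq:energy}
\int_K(f^n)^*\omega\wedge T^q\wedge\omega^{p-1}=O(1).
\end{equation}
The density of this measure with respect to $\sigma$ is at least $c(x)\norm{df^n|_{\F_x}}^2$. Summing with weights $n^{-2}$ shows that for almost every $x$ and large $n$,
\begin{equation}\label{eq:tangent}
\dim\F_x\geq p\quad\text{and}\quad\norm{df^n|_{\F_x}}\leq n .
\end{equation}

\medskip

{\noindent\em Step 2: geometry of the graph of $f^n$ at a typical point.}
Cover $\pk$ by finitely many balls $B_i$, each in some affine chart. Let $B$ be such a ball, not necessarily from this cover, with $\overline{3B}\cap J_{q+1}=\emptyset$. For $m\leq n$, consider the proper embedding
$$\iota_{m,n}=(\mathrm{id},f^n,f^m):\ X=2B\cap f^{-n}(2B_i)\cap f^{-m}(2B_{i'})\longrightarrow 2B\times2B_i\times2B_{i'} .$$
Given $x\in B$, we always choose the indices so that $f^n(x)\in B_i$ and $f^m(x)\in B_{i'}$.

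\begin{prop}\label{prop:typical}
There exists $A_0$ such that for almost every $x\in B$, large $n$, and all $m\leq n$:
\begin{enumerate}[\rm(i)]
\item $\iota_{m,n}$ has size $n^{-A_0}$ at $x$;
\item $(f^m)^*\omega\leq n^{A_0}\Omega_n$ at $x$.
\end{enumerate}
Moreover, let $\mathcal B_n(x)$ be the ball of radius $n^{-A_0-1}$ about $x$ for the Riemannian distance of $\Omega_n$. Given a sequence $(\tau_n)$ of finite positive measures, for almost every $x\in B$ and large $n$,
\begin{equation}\label{eq:transfer}
\tau_n(\mathcal B_n(x))\leq n^2d^{-qn}\norm{\tau_n}.
\end{equation}
\end{prop}

\begin{proof}
Write $\iota=\iota_{m,n}$ and $\iota'=(\mathrm{id},f^n)=L\iota$. In the coordinates of $B$, the psh functions $\log\norm{\wedge^kd\iota}$ and $\log\norm{\wedge^kd\iota'}$ lie between $0$ and $Cn$. Call $\kappa$ and $\kappa'$ their $dd^c$. By Lemma \ref{lem:mass} the volume of $X$ is $O(d^{qn})$, and this remains true with the tripled balls. By Stokes' formula, $V(X)$ and $\int_X\kappa'\wedge\beta^{k-1}$ are thus $O(nd^{qn})$.

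Let $G_i$ be a potential of $T$ in the chart of $B_i$, and $\varphi(x,x')=\abs x^2+G_i(x')$. Then $S=dd^c(\varphi\circ\iota')$ satisfies $S^k\geq cd^{qn}\sigma$. By Theorem \ref{thm:size}, (i) fails on a set of measure $O(n^{1-cA_0})$.

For (ii), put $u=\log\norm{\wedge^kd\iota}-\log\norm{\wedge^kd\iota'}$. This function is smooth, with $0\leq u\leq Cn$, $dd^cu\geq-\kappa'$ and $(\beta')^k=e^{-2u}\beta^k$. So Lemma \ref{lem:interpolation} applies with $\Theta=\kappa'$ and $V=Cnd^{qn}$. Since $\beta'\leq\beta$, we have $\beta\leq e^{2u}\beta'$. Hence (ii) also fails on a set of measure $O(n^{1-cA_0})$. For large $A_0$, summing over $m$, $i$, $i'$ and applying the Borel--Cantelli lemma gives (i) and (ii).

Let $\mathcal G_n\subset B$ be the set where (i) holds for $m=0$. For $x\in\mathcal G_n$ and large $n$, the double of $\mathcal B_n(x)$ lies in the part of the graph given by (i) over the ball of half the radius. The CLN inequality for $(dd^c)^k$ on a ball of $\cc^k$ is scale invariant, so this part has $S^k$-mass $O(1)$, hence $\sigma$-mass $O(d^{-qn})$. It follows that $\sigma(\mathcal G_n\cap\mathcal B_n(x'))\leq Cd^{-qn}$ for every $x'$. By Fubini's theorem,
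$$\int_{\mathcal G_n}\tau_n(\mathcal B_n(x))\,d\sigma(x)\leq Cd^{-qn}\norm{\tau_n},$$
and \eqref{eq:transfer} follows from the Borel--Cantelli lemma.
\end{proof}

Expansion now comes from a volume count, in the spirit of \cite{bd,fatou,dgv}.

\begin{proof}[Proof of Theorem \ref{thm:directions}]
By Lemma \ref{lem:mass} and \eqref{eq:transfer}, for almost every $x$ and large $n$,
\begin{equation}\label{eq:thin}
\int_{\mathcal B_n(x)}\Omega_n^{q-1}\wedge\omega^{p+1}\leq Cn^2d^{-n}.
\end{equation}
Let $\Psi:B(0,n^{-A_0})\to2B$ be the parameterization given by (i) for $m=0$, so that $\Psi^*\Omega_n$ is uniformly comparable to the Euclidean metric. The pull-back of the measure in \eqref{eq:thin} has density comparable to the subharmonic function $\norm{\wedge^{p+1}d\Psi}^2$. Therefore $\norm{\wedge^{p+1}d\Psi_0}\leq n^Cd^{-n/2}$.

Let $s_1\geq\dots\geq s_k$ be the singular values of $df^n_x$. Those of $d\Psi_0$ are comparable to $(1+s_j^2)^{-1/2}$, so $\prod_{j\geq q}(1+s_j^2)\geq n^{-C}d^n$. By \eqref{eq:tangent}, $s_{q+1}\leq n$. We conclude that $s_q\geq n^{-C}d^{n/2}$.

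The restriction of $df^n_x$ to any $(p+1)$-plane has norm at least $s_q$. In view of \eqref{eq:tangent}, this forces $\dim\F_x=p$, so $t_x$ is decomposable. Applying the same remark to $\F_x\oplus\cc v$, with $v$ a unit vector orthogonal to $\F_x$, gives $\norm{df^n_xv}\geq s_q-n$.
\end{proof}

In particular, the density of the measure in \eqref{eq:energy} is uniformly comparable to $\norm{df^n|_{\F_x}}^2$.

\medskip

{\noindent\em Step 3: boxes and formal leaves.}
Choose affine coordinates $(z,w)\in\cc^p\times\cc^q$, and put $\pi(z,w)=z$. For a generic choice, the hyperplane at infinity has measure zero and $\ker\pi$ is transverse to $\F_x$ for almost every $x$. Outside $J_{q+1}$, the measure $\sigma$ is then equivalent to
$$\sigma'=T^q\wedge\pi^*\Leb=\int\mu_z\,dz,\qquad\text{where }\mu_z=(T|_{\pi^{-1}(z)})^q .$$
The slices $\mu_z$ have no atoms, because $T$ has continuous potentials.

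Fix a typical point $x=(z_0,w_0)$ and a large $n$. Among the coordinates of a chart with $f^n(x)\in B_i$, select $q$ coordinates $\eta_n$ such that $\abs{d\eta_n(v)}\geq c\norm v$ on $df^n_x(\ker\pi)$. There are finitely many possibilities for $\eta_n$. We subtract a constant so that $\eta_n(f^n(x))=0$, and put $E_n=(\pi,\eta_n\circ f^n)$.

\begin{prop}\label{prop:box}
There is an integer $A\geq3$ with the following property, where $r_n=n^{-A}$. For almost every $x$ and large $n$, $E_n$ has an inverse branch
$$\Phi_n:B(z_0,r_n)\times B(0,r_n)\to\mathcal B_n(x),\qquad\Phi_n(z,y)=(z,h_n(z,y)),$$
such that $\Phi_n(z_0,0)=x$, the map $f^m\circ\Phi_n$ is $r_n^{-1}$-Lipschitz for every $m\leq n$, and $\norm{\partial_yh_n}\leq r_n^{-1}d^{-n/2}$.
\end{prop}

\begin{proof}
Split a tangent vector at $x$ as $v=v'+v''\in\F_x\oplus\ker\pi$. Then $\norm{v'}\leq C(x)\abs{\pi v}$, and by Theorem \ref{thm:directions}, $\norm{df^nv'}\leq n\norm{v'}$ and $\norm{v''}\leq\norm{df^nv''}\leq C\abs{d\eta_n\,df^nv''}$. Hence $\norm v_{\Omega_n}\leq n^2\abs{dE_n(v)}$ for large $n$.

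For $m\leq n$, read $E_n$ in the parameterization given by Proposition \ref{prop:typical}(i). It is bounded on a ball of radius $n^{-A_0}$, and by (ii) the inverse of its differential at the center has norm at most $n^C$. The inverse function theorem gives an inverse branch $\Phi_n$ on a ball of radius $n^{-C}$, on which $f^m\circ\Phi_n$ is $n^C$-Lipschitz. This branch does not depend on $m$. After reducing the radius to a smaller power of $n$, its image lies in $\mathcal B_n(x)$.

Finally, $\Phi_n^*(\Omega_n^{q-1}\wedge\omega^{p+1})\geq c\norm{\partial_yh_n}^2\Leb$. So \eqref{eq:thin} and the mean value inequality give $\norm{\partial_yh_n}\leq n^Cd^{-n/2}$ on the ball of half the radius.
\end{proof}

We shall use the following principle. If a connected set $Y\ni x$ is mapped by $E_n$ into the domain of $\Phi_n$, then $\Phi_n\circ E_n=\mathrm{id}$ on $Y$, since this equality holds on an open and closed subset of $Y$. Put $\gamma_n=h_n(\cdot,0)$. For large $n$ we obtain:
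\begin{equation}\label{eq:trap}
\begin{gathered}
\text{if $Y\ni x$ is connected, and $\pi(Y)$ and $f^n(Y)$ have diameter at most $r_n^2$,}\\
\text{then }\abs{w-\gamma_n(z)}\leq d^{-n/2}\text{ for all }(z,w)\in Y.
\end{gathered}
\end{equation}
Apply this at time $n+1$ to the graph of $\gamma_n$ over $B(z_0,r_n^4)$, whose image under $f^{n+1}$ has diameter $O(r_n^3)$. This gives
\begin{equation}\label{eq:cauchy}
\abs{\gamma_{n+1}-\gamma_n}\leq d^{-n/2}\quad\text{on }B(z_0,r_n^4).
\end{equation}
By the Cauchy estimates, the Taylor series of $\gamma_n$ at $z_0$ converge coefficientwise to a formal power series $\hat\gamma_x$. Write $\hat\gamma_x^{(\nu)}$ for its derivative of multi-index $\nu$ at the base point. Then
\begin{equation}\label{eq:jets}
\abs{\hat\gamma_x^{(\nu)}-\partial^\nu\gamma_n(z_0)}\leq C_\nu d^{-n/3}.
\end{equation}
We call the graph of $\hat\gamma_x$ the \emph{formal leaf} of $x$. Its tangent space is $\F_x$. Indeed $df^n_x$ has norm $O(n^A)$ on the tangent space to the graph of $\gamma_n$, so these spaces converge to $\F_x$ by Theorem \ref{thm:directions}.

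\medskip

{\noindent\em Step 4: approximate invariance of the transverse measure.}
Fix a smooth embedding $\xi=(\xi_s)$ of $\pk$ in a Euclidean space. Given a finite set of times $\mathcal T$, a mesh $\rho$ with $1/\rho\in\mathbb N$, and $t\in[0,1]$, define the \emph{walls}
$$Z=\bigcup_{m\in\mathcal T}\bigcup_s\set{\xi_s\circ f^m\in t+\rho\mathbb Z}.$$
For almost every $t$ we have $\sigma(Z)=0$. If $P$ is connected and avoids $Z$, then $\diam f^m(P)\leq C\rho$ for $m\in\mathcal T$. Put $m_P(z)=\mu_z(P)$.

\begin{lem}\label{lem:flux}
Let $K\subset\cc^k\setminus J_{q+1}$ be compact and $W\subset\cc^p$ open. Let $P$ range over the components of $\pi^{-1}(W)\setminus Z$ contained in $K$. The sum of the total variations of the functions $m_P$ on $W$ is bounded by a function $F(t)$ such that
$$\int_0^1F(t)\,dt\leq\frac C\rho\sum_{m\in\mathcal T}\int_K\norm{df^m|_{\F_x}}\,d\sigma(x).$$
\end{lem}

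\begin{proof}
Take smooth $\rho$-periodic functions $\theta_\e:\rr\to[0,1]$, of variation $2$ over a period, which vanish near $\rho\mathbb Z$ and tend to $1$ elsewhere as $\e\to0$. Put $\chi_\e=\prod_{m,s}\theta_\e(\xi_s\circ f^m-t)$. The function $\mathbf 1_P\chi_\e$ is smooth on $\pi^{-1}(W)$, with support proper over $W$, and $\pi_*(\mathbf 1_P\chi_\e T^q)\to m_P$ in $L^1$. Since $T^q$ is closed, the differential of this function is $\pi_*(\mathbf 1_P\,d\chi_\e\wedge T^q)$, whose mass is at most $C\int_P\norm{d\chi_\e|_{\F_x}}d\sigma$. By lower semicontinuity of the variation we may take
$$F(t)=C\liminf_{\e\to0}\int_K\norm{d\chi_\e|_{\F_x}}d\sigma .$$
The bound follows from Fatou's lemma and $\int_0^1\abs{\theta_\e'}=2/\rho$.
\end{proof}

\medskip

{\noindent\em Step 5: conclusion in the general case.}
We prove Theorem \ref{thm:smooth}. The plaques will be level sets of a labeling function, which we construct first.

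Put $n_j=2^j$, $\rho_j=r_{n_j}^3$ and $\e_j=\rho_jn_j^{-2}$. Let $Z_j$ be the walls for the times $0,\dots,n_j$ and the mesh $\rho_j$. They increase with $j$. The components of $\cc^k\setminus Z_j$ will be called \emph{cells of generation $j$}. Apply Lemma \ref{lem:flux} with $W=\cc^p$. By \eqref{eq:energy}, $\int\e_jF_j\,dt=O(2^{-j})$. So we can fix $t$ such that all walls have measure zero and $\sum\e_jF_j(t)<\infty$ for every $K$ in an exhaustion of $\cc^k\setminus J_{q+1}$.

Up to a null set, $\cc^k\setminus J_{q+1}$ is a countable disjoint union of relatively compact cells. It is enough to treat one of them, say $P_*$, of generation $j_*$. For $j\geq j_*$, let $\mathcal P_j$ be the countable set of cells of generation $j$ in $P_*$. Let $Q_j(z)$ be the dyadic cube of side $\e_j$ containing $z$, and let $m(P,Q)$ be the mean of $m_P$ on a cube $Q$. By the Poincar\'e inequality, for almost every $z$,
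\begin{equation}\label{eq:summable}
\sum_j\sum_{P\in\mathcal P_j}\abs{m(P,Q_{j+1}(z))-m(P,Q_j(z))}<\infty .
\end{equation}

\begin{lem}\label{lem:labels}
After removing a null set from $P_*$, there is a Borel function $\alpha:P_*\to\rr$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The map $(\pi,\alpha)$ is injective, and sends $\sigma'$ to Lebesgue measure on its image.
\item There is a Borel function $j(x)$ such that if $\alpha(x)=\alpha(x')$, $j\geq\max(j(x),j(x'))$ and $Q_j(\pi x)=Q_j(\pi x')$, then $x$ and $x'$ lie in the same cell of generation $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix disjoint Borel sets $N_j\subset\rr$ of infinite measure. For $P\in\mathcal P_j$ and $Q$ a dyadic cube of side $\e_j$, we define a set of labels $I(P,Q)\subset\rr$ of measure $m(P,Q)$. For fixed $Q$ these sets will be disjoint.

Start with any $I(P_*,Q)\subset N_{j_*}$ of the right measure. Suppose that $I(P,Q)$ is defined, and let $Q'\subset Q$ have side $\e_{j+1}$. First adjust the measure of $I(P,Q)$ to $m(P,Q')$, either by deleting labels or by adding labels from $N_{j+1}$, the added sets being disjoint for distinct $P$. Then cut the result into consecutive pieces, for the order of $\rr$, of measures $m(P',Q')$, where $P'$ runs through the cells of $\mathcal P_{j+1}$ contained in $P$. These pieces are the $I(P',Q')$.

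Fix a typical $z$, and follow this construction along the cubes $Q_j(z)$. Let $I_z$ be the set of labels which appear at some stage and are never deleted. Each of them determines a nested sequence of cells, its itinerary, and hence a limit point. Let $P$ be a cell. At a later stage $j$, the labels attached to subcells of $P$ have total measure $m(P,Q_j(z))$, which tends to $\mu_z(P)$. By \eqref{eq:summable}, the measure of the labels added or deleted after stage $j$ tends to $0$. So the labels in $I_z$ whose itinerary passes through $P$ have measure $\mu_z(P)$.

Thus itineraries have the same distribution under $\Leb|_{I_z}$ as under $\mu_z|_{P_*}$. In particular the limit point map sends the first measure to the second, and almost every label has the itinerary of its limit point.

In each $I(P,Q_j(z))\cap I_z$, the labels sharing an itinerary form an interval for the induced order. These intervals are null, because $\mu_z$ has no atoms, and only countably many contain more than one point. Two labels with the same itinerary eventually belong to the same $I(P,Q_j(z))$. Hence the limit point map is injective off a null set. It is jointly Borel in $z$ and the label, so by Fubini's theorem it is injective on a Borel set of full measure. Its inverse defines $\alpha$. Property (ii) holds with $j(x)$ the stage at which $\alpha(x)$ appears.
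\end{proof}

For almost every $z$ we have $\dist(z,\partial Q_j(z))>\e_j^2$ for large $j$, by the Borel--Cantelli lemma. By Lusin's theorem, $P_*$ is, up to a null set, a countable disjoint union of compact sets $\Lambda$ on which $\alpha$ is continuous, and on which this last threshold, $j(x)$ and the thresholds of Step 3 are bounded. Each $\hat\gamma_x^{(\nu)}$ is then bounded on $\Lambda$. Let $M$ be a level set of $\alpha$ in some $\Lambda$. It is a compact graph over $\pi(M)$.

Take distinct points $x=(z,w)$ and $x'=(z',w')$ in $M$, with $\delta=\abs{z-z'}$ small. Choose $j$ with $\e_{j+1}^2\leq\delta<\e_j^2$, and put $n=n_j$, so that
\begin{equation}\label{eq:scales}
n^{-C}\leq\delta\leq r_n^6 .
\end{equation}
Then $Q_j(z)=Q_j(z')$, so $x$ and $x'$ lie in one cell $P\in\mathcal P_j$. Let $\gamma_n$ and $\gamma_n'$ be the maps attached to $x$ and $x'$. Apply \eqref{eq:trap} to the union of $P$ and the graph of $\gamma'_n$ over $B(z',r_n^4)$. We get
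\begin{equation}\label{eq:close}
\abs{\gamma_n-\gamma_n'}\leq d^{-n/2}\quad\text{on }B(z',r_n^4).
\end{equation}
With \eqref{eq:jets}, this shows that $\hat\gamma_x^{(\nu)}$ and $\hat\gamma_{x'}^{(\nu)}$ equal $\partial^\nu\gamma_n(z)$ and $\partial^\nu\gamma_n(z')$ respectively, up to $O(d^{-n/3})$. By \eqref{eq:scales} this error is smaller than any power of $\delta$.

The Taylor remainder of order $N'$ of $\partial^\nu\gamma_n$ between $z$ and $z'$ is $O(r_n^{-\abs\nu}(\delta/r_n)^{N'})$. Since $r_n\geq\delta^{1/6}$, given $N$ this is $O(\delta^{N+1})$ for $N'$ large enough. The terms of degree between $N+1$ and $N'$ are $O(\delta^{N+1})$ too, because their coefficients are bounded. Therefore, uniformly on $M$,
$$\hat\gamma_{x'}^{(\nu)}=\sum_{\abs{\nu'}\leq N}\hat\gamma_x^{(\nu+\nu')}\frac{(z'-z)^{\nu'}}{\nu'!}+O(\delta^{N+1})\qquad\text{for all $\nu$ and $N$.}$$
This is the hypothesis of Whitney's extension theorem \cite{whitney}. It gives a $C^\infty$ map $h$ whose Taylor series at $\pi(x)$ is $\hat\gamma_x$ for every $x\in M$. These series do not involve $\bar z$. So $M$ is a smooth plaque whenever $\pi(M)$ has positive measure, and its tangent space at $x$ is $\F_x$.

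Given a test form $\phi$, write $\phi|_{\F_x}=\tilde\phi(x)\,\pi^*\Leb|_{\F_x}$. By Lemma \ref{lem:labels}(i),
$$\langle T^q|_\Lambda,\phi\rangle=\int_\Lambda\tilde\phi\,d\sigma'=\int_\rr\Big(\int_{\Lambda\cap\set{\alpha=s}}\phi\Big)ds .$$
Summing over $\Lambda$ and $P_*$ gives the integral representation.

It remains to bound $\dist(f^mx,f^mx')$ for large $m$ and small $\delta$. Choose an integer $b\geq1$ such that $f$ is $d^{b/3}$-Lipschitz, and put $m'=bm$. If $m'\geq n$, then $\delta\geq(bm)^{-C}$ by \eqref{eq:scales}, and there is nothing to prove. Assume $m'<n$. Each $\gamma_{i+1}-\gamma_i$ vanishes at $z$. So \eqref{eq:close}, \eqref{eq:cauchy} and the Schwarz lemma give
$$\abs{w'-\gamma_{m'}(z')}\leq d^{-n/2}+\delta\sum_{m'\leq i<n}r_i^{-4}d^{-i/2}\leq Cd^{-m'/3}\delta .$$
Hence $f^m(x')$ is within $C\delta$ of $f^m\Phi_{m'}(z',0)$. By Proposition \ref{prop:box}, the latter point is within $(bm)^A\delta$ of $f^m(x)$. Theorem \ref{thm:smooth} is proved. \qed

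\medskip

{\noindent\em Step 5': holomorphic leaves under the gap condition.}
We now prove Theorem \ref{thm:laminar}, by showing that the boxes extend over a ball of fixed radius in $z$. Note that the hypothesis implies $U\cap J_{q+1}=\emptyset$.

We first check that for every compact $K\subset U$,
\begin{equation}\label{eq:contraction}
\int_K\norm{df^n|_{\F_x}}^2d\sigma\quad\text{is negligible.}
\end{equation}
Let $\chi$ be a cutoff in $U$, and put $b_j=d^{-qn}\int\chi\,(d^nT)^j\wedge(f^n)^*\omega^{q+1-j}\wedge\omega^{p-1}$. With $g_s$ a smoothing of $g$ at scale $s$, write
$$d^nT=(f^n)^*(\omega+dd^cg_s)+dd^c\big((g-g_s)\circ f^n\big).$$
Integration by parts and Lemma \ref{lem:mass} give $b_j\leq Cs^{-2}b_{j-1}+Cs^c$. Taking for $s$ an arbitrary negative power of $n$, we see inductively that $b_q$ is negligible. This is \eqref{eq:contraction}.

Next, let $K\subset U\cap\cc^k$ be a closed ball, and consider one of the finitely many choices of $(B_i,\eta_n)$. The additive constant in $\eta_n$ plays no role here. Let $X_n$ be the part of $\mathrm{Int}(K)\cap f^{-n}(2B_i)$ where $E_n$ is a local biholomorphism. For $x'\in X_n$ with $E_n(x')=(z',y)$, consider the segments $[z',z]\times\set y$ which lift to $X_n$ starting from $x'$. Let $\Sigma(x')$ be the set of endpoints of these lifts. It is a graph over a star-shaped domain. Put
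$$e_n(x')=\int_{\Sigma(x')}(f^n)^*\omega\wedge\omega^{p-1},\qquad\tau_n=e_n\,E_n^*\Leb .$$
By uniqueness of lifts, distinct points in a fiber of $E_n$ have disjoint sets $\Sigma(x')$. Integrating over $(z',y)$ therefore gives
$$\norm{\tau_n}\leq C\int_K(f^n)^*\omega^{q+1}\wedge\omega^{p-1}.$$
We apply \eqref{eq:transfer} to the sum of these measures over all choices. For almost every $x\in\mathrm{Int}(K)$ we find that
\begin{equation}\label{eq:stars}
\int_{B(z_0,r_n)\times B(0,r_n)}e_n\circ\Phi_n\;d\Leb\quad\text{is negligible.}
\end{equation}

\begin{lem}\label{lem:long}
For such an $x$, the series $\hat\gamma_x$ converges on a ball $W_x$ about $z_0$. Its graph $\Delta_x$ satisfies $\diam f^n(\Delta_x)\leq r_n^{10}$ for large $n$. Moreover there are sets $\mathcal N_n\subset K$, which shrink to $\Delta_x$ locally uniformly over $W_x$, with the following property for large $n$. Every connected set $Y\subset\pi^{-1}(W_x)$ which meets $\Delta_x$ and satisfies $\diam f^n(Y)\leq r_n^6$ is contained in $\mathcal N_n$.
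\end{lem}

\begin{proof}
Let $n_0$ be large; the constants below do not depend on it. For $n\geq n_0$ and $1\leq\theta\leq2$, let $\mathcal V_n(\theta)$ be the component containing $x$ of
$$\set{x'\in\pi^{-1}(z_0),\ \dist(f^mx',f^mx)<\theta r_m^3\text{ for }n_0\leq m\leq n}.$$
These sets decrease with $n$. By the principle stated before \eqref{eq:trap}, $\Phi_n(z_0,\cdot)$ maps a domain $Y_n(\theta)\ni0$ of $\cc^q$ biholomorphically onto $\mathcal V_n(\theta)$. The Lipschitz bounds of Proposition \ref{prop:box} imply that
\begin{equation}\label{eq:margin}
Y_n(\theta')\text{ contains the $r_n^5$-neighborhood of }Y_n(\theta)\text{ when }\theta'-\theta\geq1/(4n^2).
\end{equation}
Put $\theta_n=1+1/n$, $R=r_{n_0}^{21}/2$, $W_n=B(z_0,\theta_nR)$ and $W_x=B(z_0,R)$. We claim that $\Phi_n$ extends to an inverse branch $W_n\times Y_n(\theta_n)\to X_n$ satisfying
\begin{equation}\label{eq:induction}
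\dist\big(f^n\Phi_n(z,y),f^n\Phi_n(z_0,y)\big)\leq r_n^{20}.
\end{equation}
For $n=n_0$ this follows from Proposition \ref{prop:box}. Assume it for $n$. On $W_n\times Y_{n+1}(\theta_n)$ define $\Psi_n(z,y)=\Phi_n(z,\phi(y))$, where $\phi(y)\in Y_n(\theta_n)$ is determined by $\Phi_n(z_0,\phi(y))=\Phi_{n+1}(z_0,y)$. By \eqref{eq:induction},
$$\abs{\eta_{n+1}f^{n+1}\Psi_n(z,y)-y}\leq Cr_n^{20}.$$
Let $\theta'$ be the midpoint of $\theta_{n+1}$ and $\theta_n$, and let $(z,y)\in W_n\times Y_{n+1}(\theta')$. By \eqref{eq:margin}, the Cauchy estimates and the contraction principle, the equation $\eta_{n+1}f^{n+1}\Psi_n(z,\tilde y)=y$ has a unique solution with $\abs{\tilde y-y}\leq Cr_n^{20}$. It is holomorphic in $(z,y)$ and equals $y$ for $z=z_0$. So $\Psi_n(z,\tilde y)$ extends $\Phi_{n+1}$ to $W_n\times Y_{n+1}(\theta')$, with image inside that of $\Phi_n$.

Since $W_n$ is convex, $\Sigma(\Phi_{n+1}(z',y))$ contains $\Phi_{n+1}(W_n\times\set y)$ for every $z'\in W_n$. The ball $W_n\cap B(z_0,r_{n+1})$ has radius at least $n^{-C}$. Hence, by \eqref{eq:stars},
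$$\int_{W_n\times Y_{n+1}(\theta')}\norm{\partial_z(f^{n+1}\Phi_{n+1})}^2d\Leb$$
is bounded by a negligible sequence independent of $n_0$. The set $W_{n+1}\times Y_{n+1}(\theta_{n+1})$ is at distance at least $n^{-C}$ from the boundary of this domain. So the mean value inequality gives \eqref{eq:induction} for $n+1$, provided $n_0$ was chosen large enough. The claim is proved.

Put $\mathcal N_n=\Phi_n(W_x\times Y_n(\theta_n))$. These sets decrease. For any choice of $y_n\in Y_n(\theta_n)$, the maps $h_n(\cdot,y_n)$ are uniformly bounded on $W_x$. They are within $d^{-n/2}$ of $\gamma_n$ on $B(z_0,r_n)$, so their Taylor series at $z_0$ tend to $\hat\gamma_x$. By Montel's theorem, $\hat\gamma_x$ converges on $W_x$ and $\mathcal N_n$ shrinks to its graph $\Delta_x$.

For $i\geq n$, the graphs of $\gamma_i$ and $\gamma_{i+1}$ are parameterized by $\Psi_i(z,0)$ and $\Psi_i(z,\tilde y)$, with $\abs{\tilde y}\leq Cr_i^{20}$. The map $f^n\Psi_i(z,\cdot)$ is defined on $B(0,r_{i+1}^5)$ and takes values in $f^n(\mathcal N_n)$, a bounded set in a chart. By the Cauchy estimates, the images under $f^n$ of the two graphs are within $Cr_i^{15}$ of each other. Summing over $i\geq n$ and using \eqref{eq:induction} gives $\diam f^n(\Delta_x)\leq r_n^{10}$.

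Finally, if $Y$ is as in the statement, $E_n$ maps the connected set $Y\cup\Delta_x$ into $W_x\times B(0,r_n^5)$, which lies in $W_x\times Y_n(\theta_n)$. Hence $Y\subset\mathcal N_n$.
\end{proof}

The disks $\Delta_x$ are compatible. Indeed, if $\Delta_{x'}$ meets $\Delta_x$, then its part over the convex set $W_x\cap W_{x'}$ lies in $\mathcal N_n$ for all large $n$, hence in $\Delta_x$.

By the theorems of Lusin and Egorov, almost every point of $U$ belongs to one of countably many compact sets $\Lambda$ of the following kind. There is an open dyadic cube $W$ with $\pi(x)\in W\Subset W_x$ for all $x\in\Lambda$. Over $\overline W$ the disk $\Delta_x$ depends continuously on $x\in\Lambda$, and Lemma \ref{lem:long} holds uniformly, with a single $K$. Restrict the disks to $\pi^{-1}(W)$, and let $\mathcal L$ be their union, which is a lamination.

Apply Lemma \ref{lem:flux} over $W$ with $\mathcal T=\set n$ and $\rho=r_n^7$. By \eqref{eq:contraction} we can choose $t=t_n$ so that the walls are null and $F(t_n)\to0$. Let $P$ range over the components meeting $\mathcal L$, and choose for each of them a disk $\Delta_P$ of $\mathcal L$ that it meets. By Lemma \ref{lem:long}, $P$ lies in $K$ and within vertical distance $o(1)$ of $\Delta_P$, uniformly in $P$. The union of these components contains $\mathcal L$ up to a null set. By the Poincar\'e inequality, $\sum_P\int_W\abs{m_P-m(P,W)}\to0$. It follows that
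$$\sum_Pm(P,W)\,[\Delta_P]\wedge\pi^*\Leb\longrightarrow\sigma'|_{\mathcal L}.$$
Let $\nu$ be a cluster value of the measures $\sum_Pm(P,W)\delta_{\Delta_P}$ on the compact set of leaves. Then $\sigma'|_{\mathcal L}=\int[\Delta]\wedge\pi^*\Leb\,d\nu(\Delta)$.

The derivatives of $f^n$ along the leaves tend to $0$. By Theorem \ref{thm:directions}, the leaves are therefore tangent to $\F_x$ at almost every $x\in\mathcal L$. As in Step 5 we conclude that $T^q|_{\mathcal L}=\int[\Delta]\,d\nu(\Delta)$. By compatibility, the restriction of $T^q$ to a finite union of such sets $\mathcal L$ is uniformly laminar over each cube of a fine dyadic subdivision. These currents increase to $T^q|_U$, and Theorem \ref{thm:laminar} is proved. \qed

\section{Further results and comments}\label{sec:further}

\subsection{Typical maps for the bifurcation measure}
We prove Theorem \ref{thm:ce}. See \cite{df} and \cite[\S2.1]{icm} for the basic facts recalled here. Put $\ell=2d-2$. The measure $\mu_{\rm bif}$ does not charge proper analytic sets. So we may work in a holomorphic family $(f_\lambda)$ with marked critical points $c_1,\dots,c_\ell$, parameterized by a ball of $\cc^\ell$ in moduli space.

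The fibered Green current $\hat T=\omega+dd^cg(\lambda,z)$ has locally H\"older potentials. Put $\zeta_{n,i}(\lambda)=f_\lambda^n(c_i(\lambda))$. The pull-back of $\hat T$ under $\lambda\mapsto(\lambda,\zeta_{n,i}(\lambda))$ is $d^nT_i$, where $T_i$ is the bifurcation current of $c_i$, and $\mu_{\rm bif}=(\sum T_i)^\ell$.

We repeat Step 2 for the graph of $\zeta_n=(\zeta_{n,i})_i$, with values in $(\pp^1)^\ell$. Put $\Omega_n=dd^c\abs\lambda^2+\sum_i\zeta_{n,i}^*\omega$. The proof of Lemma \ref{lem:mass} shows that $\Omega_n^j\wedge(dd^c\abs\lambda^2)^{\ell-j}$ has local mass $O(d^{jn})$. Since $\norm{d\zeta_n}\leq C^n$, the graph satisfies $V(X)=O(nd^{\ell n})$ in each chart. Let $\varphi$ be the sum over $i$ of local potentials of $\hat T$ in the variables $(\lambda,z_i)$. On the graph, $(dd^c\varphi)^\ell=d^{\ell n}\mu_{\rm bif}$.

As in Proposition \ref{prop:typical}, for almost every $\lambda$ and large $n$ the graph has size $n^{-A_0}$ at $\lambda$, and \eqref{eq:transfer} holds with $q=\ell$. Apply it to $\Omega_n^{\ell-1}\wedge dd^c\abs\lambda^2$. The argument for Theorem \ref{thm:directions}, now with $p=0$, shows that all singular values of the square matrix $d\zeta_n(\lambda)$ are at least $n^{-C}d^{n/2}$. In particular, for each $i$, the norms $a_n=\norm{d\zeta_{n,i}(\lambda)}$ satisfy $a_n\geq n^{-C}d^{n/2}$ for all large $n$.

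By the chain rule, in the spherical metric, $a_{n+1}\leq\abs{f_\lambda'(\zeta_{n,i})}a_n+C$. Hence for large $n_0$,
$$\prod_{n_0\leq m<n}\abs{f'_\lambda(\zeta_{m,i})}\geq\frac{a_n}{a_{n_0}}\prod_{n_0\leq m<n}\Big(1-\frac C{a_{m+1}}\Big)\geq c(\lambda)\,n^{-C}d^{n/2}.$$
The factors with $1\leq m<n_0$ vanish only when $f_\lambda^m(c_i)=c_j$ for some $j$. These relations define countably many proper analytic sets, which are null. This proves the theorem. \qed

\subsection{Fatou disks and the remaining problem}
The formal leaf of a typical point $x$ contains every Fatou disk through $x$. Indeed, let $\phi=(\phi_1,\phi_2)$ be a holomorphic germ with $\phi(0)=x$ and $(f^n\circ\phi)$ normal. These maps are uniformly Lipschitz near $0$, so \eqref{eq:trap} gives $\abs{\phi_2-\gamma_n\circ\phi_1}\leq d^{-n/2}$ on $B(0,r_n^3)$. By the Cauchy estimates, $\phi_2=\hat\gamma_x\circ\phi_1$ as formal series. Thus almost every point of $J_q\setminus J_{q+1}$ lies on at most one germ of Fatou submanifold of dimension $p$, and on none of larger dimension.

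Unlike the formal leaves, the plaques of Theorem \ref{thm:smooth} depend on choices, and they may be totally disconnected. We do not decide whether $T^q$ is laminar in the holomorphic sense for a generic $f$. By Theorem \ref{thm:laminar}, for $k=2$ it would be enough to show that the mean number of $n$-th preimages in any compact subset of $\pp^2\setminus J_2$, divided by $d^n$, is negligible for generic $f$.

\end{document}
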